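\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\price}{\mathrm{price}}

\title{Polynomial Hardness of Approximating $d$-Dimensional\\ {\sc Geometric Bin Packing}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $d$-dimensional {\sc Geometric Bin Packing}, axis-parallel boxes must be packed into as few unit cubes as possible. For constant $d$, the best known asymptotic approximation ratio is about $1.69^{d-1}$, and it has been open whether the hardness of approximation grows with $d$ at all.

We show that it grows polynomially. There is an absolute constant $c>0$ such that, for every sufficiently large constant $d$, the problem is NP-hard to approximate within $d^{c}$, even asymptotically. To our knowledge, the best previous lower bound was a constant slightly above $1$.

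We also determine the threshold for $d$-dimensional {\sc Vector Bin Packing}. Under the Unique Games Conjecture and randomized reductions, it is NP-hard to approximate within $(1-\varepsilon)\ln d$. This matches the known $\ln d+O(1)$ algorithms and sharpens Sandeep's $\Omega(\log d)$ lower bound.

The second proof adapts the principle behind the $k$-query test of Manurangsi, Nakkiran and Trevisan: weakly correlated queries to a function with no distinguished coordinate behave almost independently.
\end{abstract}

\section{Introduction}

{\sc Bin Packing} has two standard extensions to $d$ dimensions. In {\sc Geometric Bin Packing}, the items are boxes, which must be placed in unit cubes without overlap or rotation. In {\sc Vector Bin Packing}, the items are vectors in $[0,1]^d$, and the vectors in a bin must sum to at most $1$ in every coordinate. Both problems ask for the fewest bins. Throughout, $d$ is a constant and approximation ratios are asymptotic.

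For $d=1$ there is an approximation scheme~\cite{FL81}. Bansal, Correa, Kenyon and Sviridenko~\cite{BCKS06} ruled out such a scheme for the geometric problem with $d=2$, and Chleb\'ik and Chleb\'ikov\'a~\cite{CC09} obtained the explicit lower bound $1+1/2196$. For general $d$, the best known algorithm is Caprara's~\cite{Cap08}, with ratio about $1.69^{d-1}$. No lower bound growing with $d$ appears to be known, and finding one is a recognized open problem~\cite{CKPT17,San21}. We resolve it.

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $c>0$ such that, for every sufficiently large $d$, it is NP-hard to approximate $d$-dimensional {\sc Geometric Bin Packing} within an asymptotic factor of $d^c$.
\end{theorem}

The vector problem is better understood. Chekuri and Khanna~\cite{CK04} gave an $O(\log d)$-approximation, which was improved to $\ln d+O(1)$ in~\cite{BCS09,BEK16}. Sandeep~\cite{San21} proved a lower bound of $\Omega(\log d)$, leaving the leading constant open. We find this constant under Khot's Unique Games Conjecture (UGC)~\cite{Kho02}, a proof of which was recently announced~\cite{OAI26}.

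\begin{theorem}\label{thm:vector}
Assume the UGC. For every $\varepsilon>0$ and every sufficiently large $d$, it is NP-hard under randomized reductions to approximate $d$-dimensional {\sc Vector Bin Packing} within an asymptotic factor of $(1-\varepsilon)\ln d$.
\end{theorem}

\begin{figure}[h]
\centering
\begin{tabular}{c|c|c|c}
Problem & Previous hardness & This work & Approximation\\\hline
Geometric & $1+1/2196$~\cite{CC09} & $d^{\Omega(1)}$ & $\approx1.69^{d-1}$~\cite{Cap08}\\
Vector & $\Omega(\log d)$~\cite{San21} & $(1-o(1))\ln d$ (UGC) & $\ln d+O(1)$~\cite{BCS09}
\end{tabular}
\caption{Asymptotic approximability for large constant $d$.}
\end{figure}

Both results go through {\sc Set Cover} with bounded set size and bounded \emph{frequency}, which is the largest number of sets containing one element. Trevisan~\cite{Tre01} studied the first restriction, Bansal and Khot~\cite{BK10} the second, and Saket and Sviridenko~\cite{SS12} the two together. We need a sharp bound for the combination.

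\begin{theorem}\label{thm:cover}
Assume the UGC. Let $k\ge3$, $\Delta$ and $\theta\in(0,1)$ satisfy $(1-\theta)^k\ge100k/\Delta$. Consider set systems with $n$ sets, frequency at most $k$, set size at most $\Delta$ and girth greater than $3$. It is NP-hard under randomized reductions to distinguish $\OPT\le n/(k-2)$ from $\OPT>\theta n$.
\end{theorem}

The main new ingredient is a reduction whose dimension depends only polylogarithmically on the set size.

\begin{theorem}\label{thm:reduction}
For all $k,\Delta\ge2$ there are a dimension $d=(k\log\Delta)^{O(1)}$, an integer $\Gamma$, and a deterministic polynomial-time reduction with the following property. It maps a set system $\mathcal S$ of frequency at most $k$ and set size at most $\Delta$ to a family $\mathcal B$ of $d$-dimensional boxes such that
\[
\tfrac14\,\Gamma\cdot\OPT(\mathcal S)\le\OPT(\mathcal B)\le\Gamma\cdot\OPT(\mathcal S).
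\]
\end{theorem}

\subsection{Summary of Techniques}

Manurangsi, Nakkiran and Trevisan~\cite{MNT15} prove hardness of {\sc Max $k$-CSP$_R$} with a test whose $k$ queries are noisy views of a hidden centre. Using invariance and hypercontractivity, they show that a function without influential coordinates passes about as often as if the queries were independent, even though passing is a rare event. We use this principle in Theorem~\ref{thm:cover}. We keep their outer verifier and their two analytic tools. A covering problem cannot afford heavy noise, so we obtain the independence from a pairwise independent centre, an idea of Austrin and Mossel~\cite{AM09}. Random sparsification as in~\cite{Tre01} then bounds the set size. Theorem~\ref{thm:vector} follows by an encoding of cliques as bins. This is an instance of Sandeep's packing dimension~\cite{San21}, and we bound it by the method that F\"uredi and Kahn~\cite{FK86} used for poset dimension.

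Theorem~\ref{thm:reduction} rests on an argument inside a geometric bin. As in~\cite{BCKS06}, we perturb side lengths by identifiers. Take a tournament with one dimension for each vertex $\sigma$. A box of class $\sigma$ and identifier $\iota$ has side $\frac12-\iota$ in dimension $\sigma$, side $\frac12+\iota$ in the dimensions of the in-neighbors of $\sigma$, and side $1$ elsewhere. Boxes of distinct classes fit together exactly when their identifiers never increase along an arc. In a quasirandom tournament this forces most identifiers to be equal, so the bin essentially holds one set.

One tournament represents sets of size only about $d$, which limits the gap to $O(\log d)$. To represent exponentially larger sets, we use $m$ Paley tournaments on $\F_q$ in parallel. Two boxes with different identifiers then collide if they are joined by a wrongly directed arc in every coordinate. This resembles a two-query test with correlation about $q^{-1/2}$ per coordinate. We show that two exponentially small families with no distinguished coordinate contain a colliding pair, just as independent queries would. Here an operator norm bound is analogous to hypercontractivity, and \emph{spreadness} to low influences. We extract spread families by the maximal restriction argument of~\cite{GLMWZ16,ALWZ21}. Finally, each element belongs to several sets, and Reed--Solomon keys stop a bin from using the dimensions of one set to cheat on another.

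\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects definitions and cited results. Section~\ref{sec:cover} proves Theorem~\ref{thm:cover}. Section~\ref{sec:geo} proves Theorems~\ref{thm:reduction} and~\ref{thm:main}, and Section~\ref{sec:vec} proves Theorem~\ref{thm:vector}. Section~\ref{sec:open} lists open questions. Appendix~\ref{app:lc} contains the {\sc Set Cover} instances that make Theorem~\ref{thm:main} independent of the UGC.

\section{Preliminaries}\label{sec:prelim}

\subsection{Packing and Covering}

Boxes have rational sides in $(0,1]$. Two placed boxes have disjoint interiors if and only if some dimension \emph{separates} them, meaning that their open projections on that axis are disjoint. In that case their sides in that dimension sum to at most $1$.

For a set system, $\OPT$ is the least number of sets covering all elements. The system has \emph{girth greater than $3$} if, for $i\in\{2,3\}$, there are no distinct sets $S_1,\dots,S_i$ and distinct elements $e_1,\dots,e_i$ with $e_j\in S_j\cap S_{j+1}$ for all $j$, indices taken cyclically.

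An algorithm has \emph{asymptotic ratio} $\rho$ if it uses at most $\rho\cdot\OPT+o(\OPT)$ bins. Disjoint unions of copies of a set system scale $\OPT$ and preserve frequency, set size and girth. Hence all our gaps rule out asymptotic ratios as well.

\subsection{Unique Games}

A unique game consists of a biregular bipartite graph $(V,W,E)$ and a permutation $\pi_{vw}$ of $[N]$ for every edge. A labeling $\varphi$ satisfies the edge $vw$ if $\varphi(w)=\pi_{vw}(\varphi(v))$. The value of the game is the largest fraction of edges that a labeling satisfies. We use the standard biregular form of the conjecture.

\begin{conjecture}[UGC~\cite{Kho02}]
For all $\eta,\gamma>0$ there is $N$ such that it is NP-hard to distinguish unique games with $N$ labels and value at least $1-\eta$ from those with value at most $\gamma$.
\end{conjecture}

\subsection{Influences and Hypercontractivity}

Let $\mu_p$ be the $p$-biased product measure on $\{0,1\}^N$, with $p\le1/2$, and let $\hat g(S)$ denote Fourier coefficients with respect to it. The noise operator $T_\rho$ resamples each bit with probability $1-\rho$. For a fixed $\eta>0$, define the \emph{noisy influence}
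\[
\Inf_j[g]=\sum_{S\ni j}(1-\eta)^{|S|}\hat g(S)^2 .
\]
It is convex in $g$. If $g$ takes values in $[0,1]$, then $\Inf_j[g]\le1$ and $\sum_j\Inf_j[g]\le1/\eta$.

\begin{theorem}[Hypercontractivity, {\cite[Chapter 10]{OD14}}]\label{thm:hyper}
If $r>2$ and $0\le\rho\le(r-1)^{-1/2}p^{1/2-1/r}$, then $\|T_\rho g\|_r\le\|g\|_2$ for every $g$.
\end{theorem}

The bound on $\rho$ tends to $1$ as $r\to2$, so every $\rho<1$ is admissible for some $r\in(2,3]$.

\subsection{Paley Tournaments}

Let $q\equiv3\pmod4$ be prime and let $\chi$ be the quadratic character of $\F_q$. Write $\sigma\to\sigma'$ if $\chi(\sigma'-\sigma)=1$. For $\sigma\ne\sigma'$, exactly one of $\sigma\to\sigma'$ and $\sigma'\to\sigma$ holds. We have
\begin{equation}\label{eq:paley}
2\cdot\mathbf 1[\sigma\to\sigma']=1+H(\sigma,\sigma'),\qquad H(\sigma,\sigma')=\chi(\sigma'-\sigma)-\mathbf 1[\sigma=\sigma'].
\end{equation}
The matrix $(\chi(\sigma'-\sigma))$ has operator norm $\sqrt q$, so $\|H\|\le2\sqrt q$.

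\section{Inapproximability of Sparse {\sc Set Cover}}\label{sec:cover}

\subsection{Parameters}

Fix $k,\Delta,\theta$ as in Theorem~\ref{thm:cover}, and note that $\Delta>300$. Set
\[
p=\frac1{k-1},\qquad \eta=\frac1{100\Delta k^2},\qquad \xi=\frac{(1-\theta)^k}{4}.
\]
Let $\mathcal D$ be the following distribution on $\{0,1\}^k$. With probability $p^2$ it is the all-ones string, and otherwise it is a uniformly random string with exactly one $1$. Each bit equals $1$ with probability $p^2+(1-p^2)/k=p$, and each pair of bits equals $11$ with probability $p^2$. So $\mathcal D$ is pairwise independent and never outputs the all-zeros string.

A \emph{centre} is a $k\times N$ matrix whose columns are drawn independently from $\mathcal D$. We denote its rows by $z^{(1)},\dots,z^{(k)}$.

\subsection{Invariance for Noisy Low-Influence Functions}

The next lemma is a special case of Mossel's invariance principle~\cite{Mos10}. We include the short proof.

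\begin{lemma}\label{lem:inv}
There is $\delta>0$, independent of $N$, such that every $g:\{0,1\}^N\to[0,1]$ with $\max_j\Inf_j[g]\le\delta$ satisfies
\[
\E_z\prod_{i=1}^k(T_{1-\eta}g)(z^{(i)})\ge(\E g)^k-\xi .
\]
\end{lemma}

\begin{proof}
Let $h=T_{1-\eta}g$. Replace the columns of the centre, one at a time, by columns of independent $p$-biased bits. At the end the expectation is $(\E g)^k$.

For column $j$, write $h=h_0+h_j$, where $h_0$ is the average of $h$ over coordinate $j$, and expand the product. Both $|h_0|$ and $|h_j|$ are at most $1$. By pairwise independence, terms with at most two factors $h_j$ have the same expectation before and after the replacement. Each row always has distribution $\mu_p$, so H\"older's inequality bounds the expectation of every other term by $\|h_j\|_3^3$ in absolute value.

Apply Theorem~\ref{thm:hyper} with $\rho=\sqrt{1-\eta}$, writing $T_{1-\eta}=T_\rho T_\rho$. For some $r\in(2,3]$ depending only on $p$ and $\eta$, this gives
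\[
\|h_j\|_3^3\le\|h_j\|_r^r\le\Inf_j[g]^{r/2}.
\]
The total error is therefore at most $2^{k+1}\delta^{r/2-1}/\eta$, which is at most $\xi$ for small $\delta$.
\end{proof}

\subsection{Reducing Unique Games to {\sc Set Cover}}

\subsubsection{The Test}

Take a unique game with completeness $1-\eta$ and soundness $\gamma<\xi\delta^2\eta/4$. Let $n_0=|W|(k-1)^N$, let $t$ be a large multiple of $2k$, and put $n=tn_0$. For each $w\in W$ and $x\in\{0,1\}^N$, create $t(k-1)^N\mu_p(x)$ sets, called the \emph{clones} of $(w,x)$. This number is an integer and is at least $t$. There are $n$ sets in total.

We create $L=\Delta n/(2k)$ elements independently, each as follows.
\begin{enumerate}
\item Pick $v\in V$ uniformly, independent uniform neighbors $w_1,\dots,w_k$ of $v$, and a centre $z$.
\item Obtain $x^{(i)}$ from $z^{(i)}$ by resampling each bit with probability $\eta$.
\item For each $i$, put the element in a uniformly random clone of $(w_i,\pi_{vw_i}x^{(i)})$. Here $\pi x$ is the string with $(\pi x)_{\pi(j)}=x_j$.
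\end{enumerate}
Then delete every element that lies in a set of size above $\Delta$ or on a cycle of length $2$ or $3$. The resulting system has the required frequency, set size and girth.

Few elements are deleted. Each of the $k$ sets chosen for an element is uniform, so the size of a set is binomial with mean at most $\Delta/2$. By the Chernoff bound, oversized sets account for at most $n(\Delta/2)e^{-\Delta/6}$ deletions in expectation. An element lies in two given sets with probability at most $k^2/t^2$. So the expected number of cycles of length $i$ is at most $(Lnk^2/t^2)^i\le(\Delta kn_0^2)^i$, which does not depend on $t$. For $t$ a large enough polynomial in $n_0$, fewer than $n$ elements are deleted with probability at least $0.99$.

\subsubsection{Completeness Analysis}

Let $\varphi$ satisfy a $1-\eta$ fraction of the edges. Choose the $pn$ clones of the pairs $(w,x)$ with $x_{\varphi(w)}=1$. Column $\varphi(v)$ of the centre contains a $1$. An element is covered if that bit is not resampled and all $k$ edges $vw_i$ are satisfied, so it is missed with probability at most $2k\eta$. By Markov's inequality, with probability at least $0.99$ at most $n/k^2$ elements are missed. Adding one set for each of them gives $\OPT\le n/(k-1)+n/k^2\le n/(k-2)$.

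\subsubsection{Soundness Analysis}

Suppose the game has value at most $\gamma$, and fix a family of at most $\theta n$ sets. Let $g_w(x)$ be the fraction of clones of $(w,x)$ outside the family, and let $g_v(x)=\E_{w\sim v}g_w(\pi_{vw}x)$. Then $\E_v\E g_v\ge1-\theta$, and a random element is missed with probability
\[
\E_v\E_z\prod_{i=1}^k(T_{1-\eta}g_v)(z^{(i)}).
\]

Call $v$ \emph{influential} if $\Inf_j[g_v]>\delta$ for some $j$, and in that case label $v$ with $j$. By convexity, at least a $\delta/2$ fraction of the neighbors $w$ of $v$ have $\Inf_{\pi_{vw}(j)}[g_w]\ge\delta/2$. Each $w$ has at most $2/(\delta\eta)$ coordinates with influence at least $\delta/2$; label it with a random one. If a $\xi$ fraction of $V$ were influential, this labeling would have expected value at least $\xi\delta^2\eta/4>\gamma$. So less than a $\xi$ fraction of $V$ is influential.

By Lemma~\ref{lem:inv} and Jensen's inequality, an element is missed with probability at least $(1-\theta)^k-2\xi\ge50k/\Delta$. Thus the family misses at least $25n$ elements in expectation, and it misses fewer than $n$ with probability at most $e^{-11n}$. By a union bound over at most $2^n$ families, with high probability every such family misses at least $n$ elements. One of these survives the deletion, so $\OPT>\theta n$. This proves Theorem~\ref{thm:cover}.\qed

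\section{Inapproximability of {\sc Geometric Bin Packing}}\label{sec:geo}

We first make the set system partite. Let $f=2k$. Replace each set $S$ by copies $(S,a)$ for $a\in[f]$, and call $a$ the \emph{mode} of the copy. Replace each element $e$ by the pairs $(e,\psi)$, where $\psi$ is an injection from the sets containing $e$ into $[f]$. Put $(e,\psi)$ in $(S,\psi(S))$ for each $S\ni e$.

The optimum grows by a factor between $k$ and $2k$. For the upper bound, take all copies of a cover. For the lower bound, take a cover of the new system. The sets $S$ with more than $k$ chosen copies cover the old system, since otherwise a greedily chosen $\psi$ would avoid all chosen copies.

After adding singleton sets, which do not change the optimum, every element $e$ lies in exactly one set $S_a(e)$ of each mode $a$. Set sizes are at most $\Delta'=\Delta f^k$. Call this system $\mathcal S'$. We will construct boxes $\mathcal B$ with
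\begin{equation}\label{eq:goal}
\tfrac12\,q^\ell\,\OPT(\mathcal S')\le\OPT(\mathcal B)\le q^\ell\,\OPT(\mathcal S'),
\end{equation}
for the parameters $q,\ell$ below. This gives Theorem~\ref{thm:reduction} with $\Gamma=2kq^\ell$.

\subsection{Parameters}

We make no attempt to optimize the constants.
\begin{itemize}
\item $\nu$ is the least multiple of $5$ with $2^\nu\ge f\Delta'$.
\item $\ell=100\nu$, \ $m=2\ell+\nu$, \ $C=500$.
\item A \emph{block} is a pair $(a,i)\in[f]\times[m]$, and $a$ is its mode. There are $J=fm\ge2010$ blocks.
\item $q$ is the least prime with $q\equiv3\pmod4$ and $q\ge J^{20}$. Thus $q=O(J^{20})$ and $2^m\le q^\nu$.
\item The dimension is $d=Jq^{C+1}$.
\end{itemize}

Let $\mathcal P$ be the space of polynomials in $\F_q[X]$ of degree less than $\ell$. A \emph{point} is a pair $\tau=(x,y)\in\mathcal P^2$. For a mode $a$, put $\lambda_a(\tau)=y+ax$. The level sets of $\lambda_a$ are the \emph{lines of mode $a$}. Two distinct points lie on at most one common line.

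Each block $b=(a,i)$ receives a set $\Xi_b$ of $C$ field elements, and these sets are pairwise disjoint. The \emph{key} $\kappa_b(\tau)\in\F_q^C$ is the list of values of $\lambda_a(\tau)$ on $\Xi_b$.

\begin{lemma}\label{lem:keys}
The sets $\Xi_b$ can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] For $\tau\ne\tau'$, fewer than $\nu$ blocks $b=(a,i)$ have $\lambda_a(\tau)\ne\lambda_a(\tau')$ and $\kappa_b(\tau)=\kappa_b(\tau')$.
\item[(b)] On a line of mode $a$, prescribing the keys of $s\le\ell/C$ blocks of other modes leaves exactly a $q^{-Cs}$ fraction of the points.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $CJ$ disjoint subsets of $\F_q$, each of size at least $\ell\sqrt q$, and draw one element from each to form the sets $\Xi_b$. A nonzero polynomial in $\mathcal P$ vanishes on $\Xi_b$ with probability at most $q^{-C/2}$, independently for different $b$. A union bound over $\tau-\tau'$ and over sets of $\nu$ blocks shows that (a) fails with probability at most $q^{2\ell}J^\nu q^{-C\nu/2}<1$.

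For (b), parametrize the line $\lambda_a=\lambda$ by $x$. On this line $\lambda_{a'}=\lambda+(a'-a)x$. So the prescribed keys fix the values of $x$ at $Cs\le\ell$ distinct field elements.
\end{proof}

\subsection{The Boxes}

Greedily color the elements of $\mathcal S'$ with $f\Delta'\le q^\nu$ colors so that elements of a common set get different colors. View the color of $e$ as a polynomial $c_e$ of degree less than $\nu$. Fix distinct $\zeta_1,\dots,\zeta_m\in\F_q$.

A \emph{lifted set} is a pair $(S,\lambda)$ with $S\in\mathcal S'$ and $\lambda\in\mathcal P$. Give the lifted sets distinct rational \emph{identifiers} in $(0,1/6)$.

There is one box for every tuple
\[
(e,\tau,z,\omega),\qquad \tau=(x,y)\in\mathcal P^2,\quad z\in\mathcal P,\quad \omega\in\{0,1\}^{J-m}.
\]
We say that the box lies at the point $\tau$, and we attach the following data to it.
\begin{itemize}
\item Its \emph{polynomial} is $P=z+X^\ell x+X^{2\ell}c_e$, which has degree less than $m$.
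\item In block $b=(a,i)$ it has key $\kappa_b=\kappa_b(\tau)$ and \emph{class} $\sigma_b=P(\zeta_i)$.
\item In mode $a$ it \emph{belongs to} the lifted set $(S_a(e),\lambda_a(\tau))$, whose identifier we denote by $\iota_a$.
\end{itemize}
The dimensions are the triples $(b,\kappa,\sigma)$ with $\kappa\in\F_q^C$ and $\sigma\in\F_q$. For $b=(a,i)$, the side of the box in dimension $(b,\kappa,\sigma)$ is
\[
\begin{cases}
\frac12-\iota_a&\text{if }\kappa=\kappa_b\text{ and }\sigma=\sigma_b,\\
\frac12+\iota_a&\text{if }\kappa=\kappa_b\text{ and }\sigma\to\sigma_b,\\
1&\text{otherwise.}
\end{cases}
\]
So each box has exactly one \emph{thin} side in each block. The number of boxes per element is a constant, and the reduction runs in polynomial time.

\subsection{Completeness Analysis}

We claim that all boxes of a lifted set $(S,\lambda)$ of mode $a$ fit in one bin. They have the same identifier $\iota_a$ and the same keys in all blocks of mode $a$. In these blocks, start every thin side at $0$ and end every side of length $\frac12+\iota_a$ at $1$. In each of the other $J-m$ blocks, push the thin side to $0$ or to $1$ according to the corresponding bit of $\omega$. Place all remaining sides arbitrarily.

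Boxes that differ only in $\omega$ are separated in a block of another mode. Any other two boxes of $(S,\lambda)$ have different polynomials, because elements of $S$ have different colors and $x$ determines $\tau$ on the line. So they have different classes in some block $b$ of mode $a$, say $\sigma\to\sigma'$. The dimension $(b,\kappa_b,\sigma)$ separates them.

Using one bin for each $\lambda$ and each set $S$ of an optimal cover gives the upper bound in~\eqref{eq:goal}.

\subsection{Collisions Between Spread Families}

Fix a packed bin. In this subsection and the next, all boxes are in this bin.

A thin side is longer than $1/3$, so its open projection contains $1/3$ or $2/3$. Let the \emph{half} $h_b$ of a box be $0$ if its thin projection in block $b$ contains $1/3$, and $1$ otherwise. The \emph{state} of the box in $b$ is $(\kappa_b,\sigma_b,h_b)$.

\begin{fact}\label{fact:sep}
No dimension of a block $b=(a,i)$ separates two boxes $u,v$ if any of the following holds:
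\begin{enumerate}
\item[(i)] $\kappa_b(u)\ne\kappa_b(v)$;
\item[(ii)] $\sigma_b(u)=\sigma_b(v)$ and $h_b(u)=h_b(v)$;
\item[(iii)] $\sigma_b(u)\to\sigma_b(v)$ and $\iota_a(u)<\iota_a(v)$.
\end{enumerate}
\end{fact}

\begin{proof}
In a separating dimension, one box is thin and the other has side less than $1$. This forces equal keys, which proves (i). Now assume that the keys are equal. In case (ii), both boxes are thin in the same dimension, and their projections there share a point. In case (iii), $u$ has side $1$ where $v$ is thin. Where $u$ is thin, the two sides sum to $1-\iota_a(u)+\iota_a(v)>1$.
\end{proof}

Fix a mode $a$. Call the blocks of mode $a$ \emph{own} and the others \emph{foreign}. An \emph{$a$-restriction} $Q$ prescribes the class and half in $r$ own blocks, and the state in $s\le\ell/C$ foreign blocks. The remaining blocks are \emph{free}. For a family $B$ of boxes, $B_Q$ denotes the subfamily obeying $Q$. Define
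\[
\price(Q)=q^{2r/3+2s},\qquad \mu(Q)=q^{-r-Cs}.
\]

Let $\beta=2q^{-2/3}$. A nonempty family obeying $Q$ is \emph{$(a,Q)$-spread} if a uniformly random member satisfies
\begin{equation}\label{eq:spread}
\Pr[\sigma_I=\alpha]\le3\beta^{|I|},\qquad \Pr[\sigma_I=\alpha,\ \kappa_b=\kappa]\le\frac6q\,\beta^{|I|}
\end{equation}
for every set $I$ of free own blocks, every free foreign block $b$, and all values $\alpha,\kappa$. Here $\sigma_I$ is the tuple of classes in the blocks of $I$.

\begin{lemma}[Main Lemma]\label{lem:collide}
If $U$ and $U'$ are both $(a,Q)$-spread, then $\iota_a(u)\ge\iota_a(v)$ for some $u\in U$ and $v\in U'$.
\end{lemma}

\begin{proof}
Draw $u\in U$ and $v\in U'$ uniformly and independently. Let $I_0$ be the set of free own blocks. By~\eqref{eq:paley},
\[
\Phi(u,v):=\prod_{b\in I_0}2\cdot\mathbf 1[\sigma_b(u)\to\sigma_b(v)]=\sum_{I\subseteq I_0}H^{\otimes I}(\sigma_I(u),\sigma_I(v)).
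\]
The squared Euclidean norm of a probability vector is at most its largest entry. By~\eqref{eq:spread}, the term indexed by $I$ therefore has expectation at most $3(2\sqrt q\,\beta)^{|I|}=3(4q^{-1/6})^{|I|}$ in absolute value. The term $I=\emptyset$ equals $1$. Since $q^{1/6}\ge50m$, we have $(1+4q^{-1/6})^m\le1.1$. Hence $\E\Phi\ge0.7$.

Now let $b$ be a free foreign block. Multiplying the term indexed by $I$ by $\mathbf 1[\kappa_b(u)=\kappa_b(v)]$ gives a matrix indexed by pairs $(\sigma_I,\kappa_b)$. This matrix is the tensor product of $H^{\otimes I}$ with an identity matrix, so it has the same norm. The second inequality of~\eqref{eq:spread} then gives
\[
\E\bigl[\Phi\cdot\mathbf 1[\kappa_b(u)=\kappa_b(v)]\bigr]\le\frac6q\,(1+4q^{-1/6})^m\le\frac7q .
\]
Since $7J/q<0.7$, some pair $u,v$ has $\Phi(u,v)>0$ and different keys in every free foreign block.

Suppose that $\iota_a(u)<\iota_a(v)$, so in particular $u\ne v$. Fact~\ref{fact:sep} applies to every block: case (i) to the free foreign blocks, case (ii) to the blocks of $Q$, and case (iii) to $I_0$. So $u$ and $v$ overlap, a contradiction.
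\end{proof}

\subsection{The Structure of a Bin}

Define the \emph{weight} of a family of boxes by $w(B)=|B|/(q^{2\ell}2^{J-m})$.

On a fixed line, the polynomial of a box determines all its keys and classes. By Fact~\ref{fact:sep}(ii), at most $2^J$ boxes of the bin on that line share a polynomial. There are $q^m$ polynomials, and $q^m2^J/(q^{2\ell}2^{J-m})=q^\nu2^m\le q^{2\nu}$. Therefore:
\begin{equation}\label{eq:line}
\begin{array}{c}
\text{the boxes of the bin that lie on a given line and whose polynomials}\\
\text{lie in a given set of density $\phi$ have weight at most $q^{2\nu}\phi$.}
\end{array}
\end{equation}

\begin{lemma}\label{lem:heavy}
For every nonempty subfamily $B$ of the bin, some line carries at least a $q^{-4\nu}$ fraction of $B$. In particular, $w(B)\le q^{6\nu}$.
\end{lemma}

\begin{proof}
Consider conditions $Q$ that prescribe the states of $s\le2\nu$ blocks. Choose one that maximizes $q^{2s}|B_Q|$.

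Suppose that $s<2\nu$. By maximality, in any other block each state occurs in at most a $q^{-2}$ fraction of $B_Q$. So each key occurs in at most a $2/q$ fraction. Fix $u\in B_Q$. Since $2J<q$, some $v\in B_Q$ has a different key from $u$ in every block outside $Q$. By Fact~\ref{fact:sep}, $u$ and $v$ overlap, a contradiction.

So $s=2\nu$ and $|B_Q|\ge q^{-4\nu}|B|$. By Lemma~\ref{lem:keys}(a), any two distinct points occurring in $B_Q$ lie on a common line whose mode contains more than $\nu$ of the blocks of $Q$. At most one mode has this property, so $B_Q$ lies on a single line. The last claim follows from~\eqref{eq:line}.
\end{proof}

A \emph{piece} is a family of boxes that belong to one lifted set, of some mode $a$, and obey one $a$-restriction $Q$ with $r\le\ell$. Its \emph{measure} is $\mu(Q)$.

\begin{lemma}\label{lem:structure}
Every bin can be partitioned into a \emph{main part} contained in one lifted set, pieces of total measure at most $1/(4f)$, and \emph{junk} of weight at most $1/4$.
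\end{lemma}

\begin{proof}
\emph{Step 1: heavy lines.} While the remaining boxes on some line have weight at least $q^{-5\nu}$, move them to a family $B^a$, where $a$ is the mode of the line. By Lemma~\ref{lem:heavy}, this happens at most $q^{11\nu}$ times, and the boxes left at the end have weight at most $q^{-\nu}$. Declare them junk.

\emph{Step 2: finding a piece.} Fix $a$, and let $B\subseteq B^a$ have weight at least $q^{-\nu}$. Choose an $a$-restriction $Q$ maximizing $\price(Q)\,w(B_Q)$. Comparing with the empty restriction gives
\begin{equation}\label{eq:max}
\price(Q)\,w(B_Q)\ge w(B)\ge q^{-\nu}.
\end{equation}

On a line of mode $a$, the polynomials of boxes obeying $Q$ lie in a set of density $\phi\le q^{-r}$, because $Q$ prescribes $r\le m$ values of $P$. If $r\le\ell$, then in fact $\phi\le q^{-r-Cs}$. Indeed, the foreign keys leave a $q^{-Cs}$ fraction of the choices of $x$ by Lemma~\ref{lem:keys}(b). Whatever the other coefficients of $P$ are, the own classes then leave a $q^{-r}$ fraction of the choices of $z$.

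The family $B^a$ lies on at most $q^{11\nu}$ lines of mode $a$, so~\eqref{eq:line} gives $w(B_Q)\le q^{13\nu}\phi$. Together with~\eqref{eq:max}, this yields $\price(Q)\,\phi\ge q^{-14\nu}$. If $r>\ell$, the left side is at most $q^{-\ell/3+2\ell/C}<q^{-14\nu}$, which is impossible. So $r\le\ell$, and then $(C-2)s\le14\nu$. In particular, $s<\nu/5=\ell/C$.

Thus $Q$ remains an $a$-restriction after we add any free own blocks and one free foreign block. By maximality, prescribing the classes and halves on $I$ keeps at most a $q^{-2|I|/3}$ fraction of $B_Q$. Prescribing a foreign state as well keeps at most a $q^{-2|I|/3-2}$ fraction. Sum these bounds over the $2^{|I|}$ choices of halves, and over the $2q$ choices of foreign class and half. It follows that every subfamily containing at least a third of $B_Q$ is $(a,Q)$-spread.

Suppose that no value of $\iota_a$ occurs in at least a third of $B_Q$. Then some threshold on $\iota_a$ splits $B_Q$ into a lower and an upper part, each containing at least a third. This contradicts Lemma~\ref{lem:collide}. So $B_Q$ contains an $(a,Q)$-spread piece of weight at least $w(B)/(3\,\price(Q))$.

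\emph{Step 3: peeling.} Starting from $B=B^a$, remove such pieces until $w(B)<q^{-\nu}$, and declare the rest junk. Over all modes, the junk has weight at most $(f+1)q^{-\nu}\le1/4$.

Each removal multiplies $w(B)$ by at most $\exp(-1/(3\,\price(Q)))$. The weight starts at no more than $q^{6\nu}$ and is at least $q^{-\nu}$ before the last removal. Hence the pieces of mode $a$ satisfy
\[
\sum1/\price(Q)\le21\nu\ln q+1\le22\nu\ln q .
\]
For $Q\ne\emptyset$ we have $\mu(Q)\le q^{-1/3}/\price(Q)$. So the pieces with $Q\ne\emptyset$, over all modes, have total measure at most $22f\nu q^{-1/3}\ln q\le1/(4f)$.

\emph{Step 4: the main part.} We show that all pieces with $Q=\emptyset$ lie in one lifted set. Two such pieces of the same mode have the same identifier, by Lemma~\ref{lem:collide} applied in both orders. Suppose that two such pieces have different modes. Then every block is foreign for at least one of them. By~\eqref{eq:spread}, independent random boxes from the two pieces share the key of a given block with probability at most $6/q$. Since $6J<q$, some pair shares no key, and this pair overlaps by Fact~\ref{fact:sep}(i). So the pieces with $Q=\emptyset$ together form the main part.
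\end{proof}

\subsection{Soundness Analysis}

Take a packing into $M$ bins and apply Lemma~\ref{lem:structure} to each bin. We build a cover of $\mathcal S'$ for each point $\tau$.

For a set $S$ of mode $a$, consider the pieces, in all bins, that lie in $(S,\lambda_a(\tau))$ and whose prescribed foreign keys agree with those of $\tau$. Let $Y_{S,\tau}$ be the sum of $q^{-r}$ over these pieces. The cover for $\tau$ consists of
\begin{enumerate}
\item every $S$ for which $(S,\lambda_a(\tau))$ is the lifted set of the main part of some bin;
\item every $S$ with $Y_{S,\tau}\ge1/(2f)$;
\item one more set for each element that is still uncovered.
\end{enumerate}
We bound the expected number of sets of each kind for a uniformly random $\tau$.

A line contains a $q^{-\ell}$ fraction of the points, so the first kind contributes at most $Mq^{-\ell}$.

By Lemma~\ref{lem:keys}(b), a piece contributes $q^{-\ell}\mu(Q)$ to $\E_\tau\sum_SY_{S,\tau}$. So the second kind contributes at most $2f\cdot q^{-\ell}M/(4f)=Mq^{-\ell}/2$.

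Finally, let $e$ be an element not covered by the first two kinds. The boxes $(e,\tau,z,\omega)$, over all $z$ and $\omega$, have total weight $q^{-\ell}$. None of them is in a main part. A piece contains at most a $q^{-r}$ fraction of them, because it prescribes $r\le\ell$ values of $z$. Moreover, a piece contains none of them unless it is counted in $Y_{S,\tau}$ for one of the $f$ sets $S\ni e$. So the pieces contain less than half of these boxes, and the rest are junk. The total junk has weight at most $M/4$, so there are at most $Mq^\ell/2$ such pairs $(e,\tau)$. As there are $q^{2\ell}$ points, the third kind contributes at most $Mq^{-\ell}/2$.

Altogether $\OPT(\mathcal S')\le2Mq^{-\ell}$, which proves~\eqref{eq:goal}. Since $J=O(k(\log\Delta+k\log k))$ and $d=O(J^{10021})$, Theorem~\ref{thm:reduction} follows.\qed

\subsection{Proof of the Main Theorem}

Theorem~\ref{thm:reduction} loses only a factor of $4$. It therefore suffices to have hard {\sc Set Cover} instances with gap $g$ and $k\log\Delta\le g^{O(1)}$. Every larger dimension is then reached by adding sides of length $1$.

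Theorem~\ref{thm:cover} with $\theta=1/2$ and $\Delta=100k2^k$ gives such instances, with $k$ and $\log\Delta$ both linear in $g$. This yields the explicit exponent $c=10^{-5}$ under the UGC and randomized reductions. Lemma~\ref{lem:lc} in the appendix gives such instances with polynomial losses, by a deterministic reduction and with no conjecture. This proves Theorem~\ref{thm:main}.\qed

\section{Optimal Inapproximability of {\sc Vector Bin Packing}}\label{sec:vec}

Here the sharp dependence on $\Delta$ in Theorem~\ref{thm:cover} is essential. We combine it with the following encoding.

\begin{lemma}\label{lem:clique}
Let $D$ be a sufficiently large constant. Given a graph of maximum degree at most $D$, one can assign vectors in $[0,1]^{O(D\log^4D)}$ to its vertices, in randomized polynomial time, so that a set of vertices fits in one bin if and only if it is a clique.
\end{lemma}

\begin{proof}
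Let $t=\lceil\log_2D\rceil$. We first find a frugal coloring, in the sense of~\cite{HMR97}. Color the vertices at random with $D$ colors. The event that some color occurs more than $t$ times in a neighborhood $N(v)$ has probability at most $D/t!\le D^{-3}$. It shares variables with at most $D^2$ other such events. The algorithmic local lemma~\cite{MT10} therefore finds a coloring that avoids all these events. Split each color class greedily into $t+1$ independent sets. We obtain a partition into $D(t+1)$ independent sets $I$, with $|N(v)\cap I|\le t$ for every $v$.

Next, greedily give the vertices labels from $[D^2+1]$ so that vertices with a common neighbor get different labels. Fix a family of $O(t^2\log D)$ sets of labels with the following property: for any label and any $t$ other labels, some member contains the first and none of the others. Random sets of density $1/(t+1)$ have this property by a union bound.

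For each member $Z$, define two orders on the vertices. Both put the vertices with labels in $Z$ last. Within each of the two parts, one order follows a fixed numbering of the vertices and the other reverses it. Suppose that $u\in I$ is not adjacent to $v$. At most one vertex of $N(v)\cap I$ has the same label as $u$. Hence in one of our orders, $u$ comes after all of $N(v)\cap I$.

Create one coordinate for each set $I$ and each order. Let $r(u)$ be twice the position of $u$ in the order, and let $\Lambda=D+1$. Let $r^*(v)$ be the maximum of $r$ on $N(v)\cap I$, or $0$ if this set is empty. Give $u\in I$ the entry $1-\Lambda^{-r(u)}$, and give $v\notin I$ the entry $\Lambda^{-1-r^*(v)}$. These numbers have polynomially many bits.

A clique containing some $u\in I$ has at most $D$ other entries, each at most $\Lambda^{-1-r(u)}$. A clique avoiding $I$ has at most $\Lambda$ entries, each at most $1/\Lambda$. So every clique fits.

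Conversely, let $u\ne v$ be nonadjacent, and let $I$ be the part containing $u$. If $v\in I$, both entries exceed $1/2$. Otherwise some order has $r(u)\ge r^*(v)+2$, and in that coordinate the two entries sum to more than $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vector}]
Fix a small $\varepsilon>0$ and a large $d$. Apply Theorem~\ref{thm:cover} with
\[
\Delta=\lfloor d/\log^6d\rfloor,\qquad\theta=\varepsilon,\qquad k=\Bigl\lfloor\frac{(1-\varepsilon)\ln\Delta}{\ln(1/(1-\varepsilon))}\Bigr\rfloor .
\]
Then $(1-\theta)^k\ge\Delta^{\varepsilon-1}\ge100k/\Delta$. The gap is
\[
\theta(k-2)\ge(1-\varepsilon)^2\ln\Delta-3\varepsilon\ge(1-3\varepsilon)\ln d .
\]
Join two elements if they lie in a common set. This graph has maximum degree at most $k\Delta$. Since the girth exceeds $3$, every clique is contained in one set. Lemma~\ref{lem:clique} therefore gives a {\sc Vector Bin Packing} instance whose optimum equals that of the set system. Its dimension is $O(k\Delta\log^4d)\le d$, and we pad it with zero coordinates. Replacing $\varepsilon$ by $\varepsilon/3$ completes the proof.
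\end{proof}

\section{Conclusions and Open Questions}\label{sec:open}

The asymptotic approximability of {\sc Geometric Bin Packing} grows at least polynomially with the dimension. We have not determined its order, which lies between $d^c$ and about $1.69^{d-1}$. Our instances have all sides above $1/3$, so a bin holds at most $2^d$ boxes, and greedy set covering approximates them within $O(d)$. A superlinear lower bound would therefore need smaller sides. It would be interesting to know whether $d^{1-o(1)}$ is the truth for large boxes, and whether a $\mathrm{poly}(d)$-approximation exists in general. Our reduction also relies on fixed orientations, and we leave open the version with rotations.

For {\sc Vector Bin Packing} the leading term is now determined under the UGC. The remaining questions are the second-order term and whether the reduction can be made deterministic.

\begin{thebibliography}{GLMWZ16}\small

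\bibitem[ALWZ21]{ALWZ21} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.}, 2021.

\bibitem[AM09]{AM09} P.~Austrin and E.~Mossel. Approximation resistant predicates from pairwise independence. \emph{Comput. Complexity}, 2009.

\bibitem[BCKS06]{BCKS06} N.~Bansal, J.~Correa, C.~Kenyon, and M.~Sviridenko. Bin packing in multiple dimensions: inapproximability results and approximation schemes. \emph{Math. Oper. Res.}, 2006.

\bibitem[BCS09]{BCS09} N.~Bansal, A.~Caprara, and M.~Sviridenko. A new approximation method for set covering problems, with applications to multidimensional bin packing. \emph{SIAM J. Comput.}, 2009.

\bibitem[BEK16]{BEK16} N.~Bansal, M.~Eli\'a\v s, and A.~Khan. Improved approximation for vector bin packing. In \emph{SODA}, 2016.

\bibitem[BK10]{BK10} N.~Bansal and S.~Khot. Inapproximability of hypergraph vertex cover and applications to scheduling problems. In \emph{ICALP}, 2010.

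\bibitem[Cap08]{Cap08} A.~Caprara. Packing $d$-dimensional bins in $d$ stages. \emph{Math. Oper. Res.}, 2008.

\bibitem[CC09]{CC09} M.~Chleb\'ik and J.~Chleb\'ikov\'a. Hardness of approximation for orthogonal rectangle packing and covering problems. \emph{J. Discrete Algorithms}, 2009.

\bibitem[CK04]{CK04} C.~Chekuri and S.~Khanna. On multidimensional packing problems. \emph{SIAM J. Comput.}, 2004.

\bibitem[CKPT17]{CKPT17} H.~Christensen, A.~Khan, S.~Pokutta, and P.~Tetali. Approximation and online algorithms for multidimensional bin packing: a survey. \emph{Comput. Sci. Rev.}, 2017.

\bibitem[Fei98]{Fei98} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 1998.

\bibitem[FK86]{FK86} Z.~F\"uredi and J.~Kahn. On the dimensions of ordered sets of bounded degree. \emph{Order}, 1986.

\bibitem[FL81]{FL81} W.~Fernandez de la Vega and G.~Lueker. Bin packing can be solved within $1+\varepsilon$ in linear time. \emph{Combinatorica}, 1981.

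\bibitem[GLMWZ16]{GLMWZ16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.}, 2016.

\bibitem[HMR97]{HMR97} H.~Hind, M.~Molloy, and B.~Reed. Colouring a graph frugally. \emph{Combinatorica}, 1997.

\bibitem[Kho02]{Kho02} S.~Khot. On the power of unique 2-prover 1-round games. In \emph{STOC}, 2002.

\bibitem[LY94]{LY94} C.~Lund and M.~Yannakakis. On the hardness of approximating minimization problems. \emph{J. ACM}, 1994.

\bibitem[MNT15]{MNT15} P.~Manurangsi, P.~Nakkiran, and L.~Trevisan. Near-optimal UGC-hardness of approximating Max $k$-CSP$_R$. arXiv preprint, 2015.

\bibitem[Mos10]{Mos10} E.~Mossel. Gaussian bounds for noise correlation of functions. \emph{Geom. Funct. Anal.}, 2010.

\bibitem[MT10]{MT10} R.~Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM}, 2010.

\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

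\bibitem[Ope26]{OAI26} OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, September 2026.

\bibitem[Raz98]{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 1998.

\bibitem[San21]{San21} S.~Sandeep. Almost optimal inapproximability of multidimensional packing problems. In \emph{FOCS}, 2021.

\bibitem[SS12]{SS12} R.~Saket and M.~Sviridenko. New and improved bounds for the minimum set cover problem. In \emph{APPROX}, 2012.

\bibitem[Tre01]{Tre01} L.~Trevisan. Non-approximability results for optimization problems on bounded degree instances. In \emph{STOC}, 2001.

\end{thebibliography}

\appendix

\section{Removing the Unique Games Conjecture from Theorem~\ref{thm:main}}\label{app:lc}

We use the following standard form of {\sc Label Cover} hardness. For every $\delta\in(0,1/2)$ there are $R,D\le\delta^{-O(1)}$ for which the following problem is NP-hard. The input is a $D$-regular bipartite graph with a map $\pi_{uv}:[R]\to[R]$ on each edge, and a labeling $\varphi$ satisfies $uv$ if $\pi_{uv}(\varphi(u))=\varphi(v)$. The task is to distinguish value $1$ from value at most $\delta$. This follows by applying parallel repetition~\cite{Raz98} to 3SAT-5~\cite{Fei98} and then duplicating vertices to equalize the degrees on the two sides.

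The next lemma is the reduction of Lund and Yannakakis~\cite{LY94} with the simplest partition system. We record it to track the parameters.

\begin{lemma}\label{lem:lc}
For every $g\ge2$ there are $k,\Delta$ with $k\log\Delta\le g^{O(1)}$ such that {\sc Set Cover} with frequency at most $k$ and set size at most $\Delta$ is NP-hard to approximate within $g$.
\end{lemma}

\begin{proof}
Take $\delta=1/(33g^2)$, and let the graph have $n$ vertices. The elements are the pairs $(uv,T)$, where $uv$ is an edge and $T\subseteq[R]$. There is one set for each vertex and label. The element $(uv,T)$ lies in the set $(u,a)$ if $\pi_{uv}(a)\in T$, and in the set $(v,b)$ if $b\notin T$. So we may take $k=2R$ and $\Delta=D2^R$.

A labeling that satisfies every edge gives a cover with $n$ sets. Conversely, a cover with at most $gn$ sets gives each vertex a list of labels. For an edge $uv$, let $T$ be the list of $v$. Since $(uv,T)$ is covered, the lists of $u$ and $v$ contain a satisfying pair. Fewer than $n/4$ vertices have lists longer than $4g$, and they meet fewer than half of the edges. Choosing labels at random from the lists therefore satisfies, in expectation, at least a $1/(32g^2)>\delta$ fraction of the edges.
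\end{proof}

\end{document}
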